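\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Waves with Degenerate Damping on the Torus]{Energy Decay for Waves with Degenerate Damping on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the wave equation on the flat torus $\T^d$, $d\ge2$, with a damping coefficient $b\ge0$ that does not vanish identically. We prove that, for every smooth $b$ and every $\eps>0$, regular solutions decay in the energy norm like $t^{-1+\eps}$. No hypothesis is made on the way $b$ vanishes, and the exponent $1$ cannot be exceeded in general. This answers a question of Anantharaman and L\'eautaud for $d\ge3$, and it removes the condition $|\nabla b|\le Cb^{1-\eps}$ from their theorem for $d=2$. For $d=2$ and $b\in C^s$, $s>\sqrt2$, we obtain the rate $t^{-(s+2)/(s+3)}$, which is optimal in this class.
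\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Waves on a compact manifold lose their energy exponentially fast if every geodesic runs through the damped region, see \cite{BLR}. On a flat torus this condition is easily violated, since a small ball misses whole strips of geodesics. The decay is then polynomial, and the rate depends on how the damping vanishes. Anantharaman and L\'eautaud \cite{AL} showed that it lies between $t^{-1/2}$ and $t^{-1}$. They also showed that in dimension two it comes close to $t^{-1}$, provided the gradient of the damping is dominated by almost the first power of the damping. This left open what happens in higher dimensions, and whether smoothness alone is enough. We settle both questions.

The guiding idea comes from the work of Krietenstein and Schrohe \cite{KS} on a degenerate boundary value problem. They invert a boundary operator with symbol $\varphi_1|\xi|+\varphi_0$, where $\varphi_1\geq 0$ may vanish in an arbitrary way, by means of two observations. First, the sign of $\varphi_1$ already implies Glaeser's inequality $|\nabla\varphi_1|^2\le C\varphi_1$, so that the symbol varies slowly on the scale $|\xi|^{-1/2}$. Second, the parametrix loses an order, but its product with the degenerate coefficient does not. We carry both observations over to the damping term $\lambda b$ of the stationary wave operator. The first gives weights that vary slowly on suitable scales. The second becomes a bound for the product of the damping with the parametrix of a transport operator, and this bound makes an induction on scales possible.

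Let $\T^d=\R^d/2\pi\Z^d$, $d\ge2$. Functions on $\T^d$ are identified with periodic functions on $\R^d$, and $\|\cdot\|$ is the norm of $L_2(\T^d)$. By a \emph{damping} we mean a bounded Borel function $b\ge0$ on $\T^d$ which has a positive lower bound on some nonempty open set $\omega$. Every continuous $b\ge0$, $b\not\equiv0$, is a damping. We consider the problem
\begin{equation}\label{eq:wave}
\partial_t^2u-\Delta u+b\,\partial_tu=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).
\end{equation}

\begin{defn}
Problem \eqref{eq:wave} is \emph{stable at rate} $t^{-\beta}$ if there is a constant $C$ such that
\[
\|\nabla u(t)\|+\|\partial_tu(t)\|\le Ct^{-\beta}\big(\|u_0\|_{H^2}+\|u_1\|_{H^1}\big)
\]
for all $t\ge1$ and all $(u_0,u_1)\in H^2(\T^d)\times H^1(\T^d)$.
\end{defn}

\subsection*{Decay rates and resolvent estimates}
Let $P_\lambda=-\Delta-\lambda^2+i\lambda b$ with domain $H^2(\T^d)$. For real $\lambda\ne0$ this operator is invertible: it is Fredholm of index zero, and an element of its kernel is a trigonometric polynomial vanishing on $\omega$. Let $\alpha>0$. By a theorem of Borichev and Tomilov \cite{BT}, in the form of \cite[Proposition 2.4]{AL}, Problem \eqref{eq:wave} is stable at rate $t^{-1/(1+\alpha)}$ if and only if
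\begin{equation}\label{eq:R}
\|P_\lambda^{-1}\|_{\mathcal L(L_2)}\le C\lambda^\alpha\quad\text{for all large }\lambda>0 .
\end{equation}

\subsection*{Main results}
\begin{thm}\label{thm:smooth}
Let $d\ge2$, and let $b\in C^\infty(\T^d)$ be nonnegative and not identically zero. Then \eqref{eq:R} holds for every $\alpha>0$. Hence \eqref{eq:wave} is stable at rate $t^{-1+\eps}$ for every $\eps>0$.
\end{thm}

If a closed geodesic avoids the support of $b$, then no rate better than $t^{-1}$ is possible, cf.\ \cite[Theorem 2.5]{AL}. Indeed, let $\xi\in\Z^d$ be its direction, and let $\chi\neq0$ be smooth, constant in the direction $\xi$ and supported off the support of $b$. Then $P_\lambda(e^{ik\xi\cdot x}\chi)$ stays bounded as $\lambda=k|\xi|\to\infty$.

We turn to dampings of finite regularity. For $s=k+\vartheta$ with $k\in\mathbb N_0$ and $0<\vartheta\le1$ we write $C^s$ for $C^{k,\vartheta}$. We shall also use the condition
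\begin{equation}\tag{$G_s$}
b(x)\le M\big(b(y)+|x-y|^s\big),\qquad x,y\in\R^d,
\end{equation}
with some $M\ge1$. It holds whenever $b^{1/s}$ is Lipschitz. This includes dampings with $|\nabla b|\le Cb^{1-1/s}$, $s\geq1$, and $b=\dist(\cdot,Z)^s$ for an arbitrary closed set $Z$. For $s\le2$ it holds for every damping in $C^s$, see Lemma \ref{lem:glaeser}.

\begin{thm}\label{thm:2d}
Let $d=2$ and $s>\sqrt2$. Suppose that the damping $b$ belongs to $C^s(\T^2)$ or satisfies $(G_s)$. Then \eqref{eq:R} holds with $\alpha=1/(s+2)$, so that \eqref{eq:wave} is stable at rate $t^{-(s+2)/(s+3)}$. In neither class can the exponent be improved.
\end{thm}

\begin{thm}\label{thm:G}
Let $d\ge2$ and $s>0$. If the damping $b$ satisfies $(G_s)$, then \eqref{eq:R} holds for every $\alpha>2/(s+2)$.
\end{thm}

In particular, the general rate $t^{-1/2}$ is not optimal for any H\"older continuous damping on $\T^d$. We do not determine the optimal exponent in $C^s$ for $d\ge3$ or for $s\le\sqrt2$, and we obtain nothing new for general dampings in $L_\infty$.

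\subsection*{Relation to previous work}
Burq and Hitrik \cite{BH} obtained rates close to $t^{-1}$ for dampings that depend on one variable and whose derivatives are dominated by powers of the damping. In \cite{AL} the rate $t^{-1/2}$ is deduced for every damping from the observability of the Schr\"odinger group. Theorem 2.6 of that paper gives \eqref{eq:R} with $\alpha=4\eps$ for $d=2$, if $b$ is sufficiently differentiable and $|\nabla b|\le Cb^{1-\eps}$ with $\eps$ small. The existence of an analogue for $d\ge3$ is one of the open questions listed in \cite[Section 2]{AL}. Theorem \ref{thm:G} provides this analogue, and Theorem \ref{thm:smooth} shows that for smooth $b$ the derivative bound is superfluous. Note that this bound is a real restriction: for $\eps<1/2$ it fails as soon as $b$ has a zero at which its Hessian does not vanish.

For dampings on $\T^2$ that depend on one variable much is known. The rate for the characteristic function of a strip is $t^{-2/3}$, by Nonnenmacher's appendix to \cite{AL} and Stahn \cite{St}. For the profile $x_+^s$ it is $t^{-(s+2)/(s+3)}$, by Kleinhenz \cite{K1} and Datchev and Kleinhenz \cite{DK}. Kleinhenz \cite{K2} also treated one-variable dampings of finite regularity, using only a derivative bound of Glaeser's type. Sun \cite{Su} and Datchev, Kleinhenz and Prouff \cite{DKP} study the influence of the shape of the damped region under assumptions on the growth of $b$. The optimality in Theorem \ref{thm:2d} is due to \cite{K1}. What is new is the upper bound for arbitrary dampings in $C^s$ or with $(G_s)$. We know of no earlier proof of the upper bounds in our three theorems, although our knowledge of the most recent preprints on the subject may be incomplete.

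Two substantial results enter the proofs as black boxes. One is Schr\"odinger observability on tori, which is used in a similar way in \cite{BH,AL}. The other is a weighted Fourier extension estimate of Carbery, Iliopoulou and Wang \cite{CIW}, which rests on decoupling \cite{BD,GIOW}. Treating a large potential locally as a polynomial goes back to Fefferman and Phong, see \cite{Fe}.

\subsection*{Outline of the paper}
For large $\lambda$, $\nu\in[\lambda^{-1},1]$ and $u\in C^\infty(\T^d)$ we let
\[
H=-\Delta-\lambda^2,\qquad V=\lambda b+\nu,\qquad \cD=\int_{\T^d}V|u|^2+\frac{|Hu|^2}{V}\,dx .
\]
Constants denoted by $C$ are independent of $\lambda$, $\nu$, $u$ and the scales $K$, $r$ introduced below. Clearly
\begin{equation}\label{eq:trivial}
\|Hu\|^2\le C\lambda\cD,\qquad \|u\|_{L_2(\omega)}^2\le C\cD .
\end{equation}
All three theorems will be derived from the following lemma.

\begin{lem}\label{lem:reduction}
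Let $0<\alpha<1$. Suppose that $\|u\|^2\le C_0\lambda^\alpha\cD$ for all large $\lambda$ and all $\nu$ and $u$ as above. Then \eqref{eq:R} holds.
\end{lem}

\begin{proof}
Let $f=P_\lambda u$. Then $Hu=f-i\lambda bu$ and $\lambda\int b|u|^2=\im\langle f,u\rangle$. Hence
\[
\cD\le\nu\|u\|^2+3\|f\|\|u\|+2\nu^{-1}\|f\|^2\le2\nu\|u\|^2+5\nu^{-1}\|f\|^2 .
\]
The choice $\nu=(4C_0\lambda^\alpha)^{-1}$ gives $\|u\|\le C\lambda^\alpha\|f\|$. This extends to $u\in H^2$ by density.
\end{proof}

In Section \ref{sec:weights} we construct slowly varying weights from $V$. In Section \ref{sec:resolvent} we use them to estimate
\begin{equation}\label{eq:Z}
Z(K)=K\|(H-iK)^{-1}Hu\|^2,\qquad K\ge1 .
\end{equation}
This quantity measures the part of $u$ with frequencies outside the shell $||\xi|^2-\lambda^2|\le K$. Once $Z(K)$ is controlled by $\cD$, observability yields $\|u\|^2\le CK\cD$, so the task is to make $K$ small. This is done in Section \ref{sec:decay}. The main obstacle is that a general smooth $b$ may vanish along narrow channels inside the damped region. They are removed one scale at a time. Section \ref{sec:2d} contains the proof of Theorem \ref{thm:2d}, which is independent of Sections \ref{sec:resolvent} and \ref{sec:decay}.

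\section{Tempered Weights}\label{sec:weights}

We write $D=-i\nabla$ and $\|u\|_w^2=\int_{\T^d}w|u|^2dx$.

\begin{defn}
Let $0<r\le1$. A Borel function $w>0$ on $\T^d$ is \emph{$r$-tempered}, with constants $M'\ge1$ and $N\ge0$, if
\[
w(x)\le M'(1+|x-y|/r)^Nw(y),\qquad x,y\in\R^d .
\]
\end{defn}

Along with $w$, also $w^{-1}$, $w^2$, $1+w$, $\min(w,1)$ and all positive multiples of $w$ are $r$-tempered, with constants that depend only on $M'$ and $N$. For all the weights below, the constants are independent of $\lambda$, $\nu$, $K$ and $r$.

\subsection*{Fourier multipliers}
Part (b) of the next lemma is the classical square function estimate for congruent cubes, cf.\ \cite{RdF}.

\begin{lem}\label{lem:mult}
Let $\psi\in C_c^\infty(\R^d)$, and let $w$ be $r$-tempered. Then
\begin{itemize}
\item[(a)] $\|\psi(rD-\zeta)u\|_w\le C\|u\|_w$ for all $\zeta\in\R^d$,
\item[(b)] $\sum_{j\in\Z^d}\|\psi(rD-j)u\|_w^2\le C\|u\|_w^2$,
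\item[(c)] $\|\sum_{j\in\Z^d}\psi(rD-j)g_j\|_w^2\le C\sum_j\|g_j\|_w^2$,
\end{itemize}
where $C$ depends only on $\psi$ and the constants of $w$.
\end{lem}

\begin{proof}
With the Schwartz function $k=\mathcal F^{-1}\psi$ we have
\[
\psi(rD-\zeta)u(x)=\int_{\R^d}k(z)e^{i\zeta\cdot z}u(x-rz)\,dz .
\]
For $\zeta=j\in\Z^d$ these are, up to a constant factor, the Fourier coefficients of the periodization of $z\mapsto k(z)u(x-rz)$. By the Cauchy--Schwarz inequality and Parseval's identity, both $|\psi(rD-\zeta)u(x)|^2$ and $\sum_j|\psi(rD-j)u(x)|^2$ are bounded by
\[
C\int_{\R^d}(1+|z|)^{-N-d-1}|u(x-rz)|^2dz .
\]
We multiply by $w(x)\le M'(1+|z|)^Nw(x-rz)$ and integrate in $x$. This proves (a) and (b). Part (c) is dual to (b) for $\bar\psi$ and $w^{-1}$.
\end{proof}

\subsection*{Dampings of finite regularity}
We use Glaeser's inequality \cite{Gl} in the following form.

\begin{lem}\label{lem:glaeser}
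Let $s'=\min(s,2)$. A damping that belongs to $C^s$ or satisfies $(G_s)$ satisfies $(G_{s'})$.
\end{lem}

\begin{proof}
As $b$ is bounded, $(G_s)$ implies $(G_{s'})$. Let $b\in C^s$. The case $s\le1$ is obvious. For $s>1$, Taylor's formula and $b\ge0$ give
\[
b(x)\le b(x)+b(2y-x)\le2b(y)+C|x-y|^{s'}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:theta}
Assume $(G_s)$ and fix $\gamma>0$. Let $0<r\le1$ and $1\le K\le\lambda$ satisfy $\lambda r^s\le\lambda^{-\gamma}K$. Then there is an $r$-tempered weight $\Theta$ with
\[
C^{-1}K\Theta\le V\le2K(1+\Theta).
\]
\end{lem}

\begin{proof}
Let $h=\lambda b/K+\lambda^{-\gamma}$. By $(G_s)$,
\[
h(x)\le Mh(y)+M\lambda^{-\gamma}(|x-y|/r)^s\le 2M(1+|x-y|/r)^sh(y).
\]
Fix an integer $m\ge2/\gamma$ and let $\Theta=\min(h,h^m)$, which is again $r$-tempered. Since $h\le1+\Theta$, we have $V\le Kh+1\le2K(1+\Theta)$. Where $\lambda b/K\ge\lambda^{-\gamma}$ we have $K\Theta\le Kh\le2V$. At all other points $K\Theta\le\lambda(2\lambda^{-\gamma})^m\le2^m\lambda^{-1}\le2^mV$.
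\end{proof}

\subsection*{Smooth dampings}
A smooth $b$ need not satisfy $(G_s)$ for any $s>2$. We therefore pass to the majorant
\[
V_r(x)=\sup_{|y-x|\le r}V(y).
\]

\begin{lem}\label{lem:smooth}
Let $b\in C^\infty$. Fix $\beta,\eps>0$ and an integer $n\ge6/\beta$. For large $\lambda$ and $0<r\le\lambda^{-\beta/2}$ the following holds.
\begin{itemize}
\item[(a)] $V_r$ is $r$-tempered.
\item[(b)] For $\eta>0$ and every ball $B$ of radius $r$,
\[
|B\cap\{V<\eta V_r\}|\le C\eta^{1/n}|B| .
\]
\item[(c)] For all $x,\zeta\in\R^d$ and $t>0$,
\[
\int_0^tV_r(x+\tau\zeta)\,d\tau\ge\lambda^{-\eps}\,t\,V_r(x).
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $B=B(x,r)$, and let $\mathfrak p$ be the Taylor polynomial of $V$ at $x$ of degree $n-1$. Since $\lambda r^n\le\lambda^{-2}$, we have $|V-\mathfrak p|\le C\lambda^{-2}t^n$ on $B(x,tr)$. As $V\ge\lambda^{-1}$, it follows that $V/2\le\mathfrak p\le3V/2$ on $B$. For $t\ge1$ we obtain
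\[
\sup_{B(x,tr)}V\le Ct^n\big(\sup_B|\mathfrak p|+\lambda^{-2}\big)\le Ct^nV_r(x).
\]
This proves (a). In particular $V_r\le C\sup_B|\mathfrak p|$ on $B$, so the set in (b) is contained in $B\cap\{|\mathfrak p|\le C\eta\sup_B|\mathfrak p|\}$. For every nonzero polynomial of degree at most $n$, the latter set has measure at most $C\eta^{1/n}|B|$ by the Remez inequality of Brudnyi and Ganzburg \cite{BG}.

For (c) fix an integer $m>3d/\eps$ and let $\varrho=\lambda^{-3/m}$. If $|y|\le\varrho$, the $m$-th difference of $V$ with step $y$ is bounded by $C\lambda^{-2}\le\frac12\inf V$. Hence $V(x)\le2\sum_{i=1}^m\binom miV(x+iy)$ for all $x$. Taking suprema over translates and using periodicity, we get
\begin{equation}\label{eq:diff}
V_r(x)\le2\sum_{i=1}^m\binom miV_r(x+iy)\quad\text{if }\dist(y,2\pi\Z^d)\le\varrho .
\end{equation}
Let $J$ be the set of all $\tau\in[0,t/m]$ with $\dist(\tau\zeta,2\pi\Z^d)\le\varrho$. Cover $\T^d$ by $C\varrho^{-d}$ Borel sets of diameter at most $\varrho$. One of them contains $\tau\zeta$ for all $\tau$ in a set $J'\subset[0,t/m]$ with $|J'|\ge\varrho^dt/C$. Choose $\tau_0\in J'$ such that at least half of $J'$ lies to the right of $\tau_0$. Then $(J'-\tau_0)\cap[0,\infty)\subset J$, so that $|J|\ge\varrho^dt/C$. Integrating \eqref{eq:diff} with $y=\tau\zeta$ over $J$ gives
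\[
|J|\,V_r(x)\le2^{m+1}\int_0^tV_r(x+\tau\zeta)\,d\tau .
\]
Since $\varrho^d=\lambda^{-3d/m}$ and $3d/m<\eps$, this proves (c) for large $\lambda$.
\end{proof}

\section{The Resolvent}\label{sec:resolvent}

In the first two subsections $K\ge1$ and $r=K^{-1/2}$, and $\Theta$ is an $r$-tempered weight with
\begin{equation}\label{eq:VTheta}
V\le2K(1+\Theta).
\end{equation}

\subsection*{Reduction to a transport operator}
Fix a real-valued $\psi\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\Z^d}\psi(\cdot-j)^2=1$. We let
\[
\psi_j=\psi(rD-j),\qquad u_j=\psi_ju,\qquad\xi_j=j/r,\qquad Q_j=\xi_j+[-1/r,1/r]^d .
\]
On functions with frequencies in $Q_j$, the operator $H$ is close to a transport operator. In fact $H=T_j+S_j$, where
\[
T_j=-iX_j+c_j,\qquad X_j=2\xi_j\cdot\nabla,\qquad S_j=|D-\xi_j|^2,
\]
and $c_j=-|\xi_j|^2-\lambda^2$ is real. For $\kappa>0$ we define
\begin{equation}\label{eq:p}
p_j^\pm(x)=\int_0^\infty\kappa\exp\Big(-\kappa\int_0^t(1+\Theta)(x\pm2\tau\xi_j)\,d\tau\Big)dt,\qquad q_j=1-p_j^- .
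\end{equation}
These functions take values in $(0,1)$. They are Lipschitz along lines in the direction $\xi_j$, and differentiation along these lines shows that
\begin{equation}\label{eq:ode}
X_jp_j^\pm=\pm\kappa\big((1+\Theta)p_j^\pm-1\big).
\end{equation}
For $\xi_j=0$ we simply have $p_j^\pm=(1+\Theta)^{-1}$. In general $p^\pm_j$ takes the place of the boundary parametrix in \cite{KS}. From \eqref{eq:ode} we obtain
\begin{equation}\label{eq:q}
X_jq_j=\kappa(\Theta p_j^--q_j),\qquad X_j(q_jp_j^+)=\kappa(\Theta p_j^+-q_j).
\end{equation}
Moreover,
\[
q_j(x)=\int_0^\infty\kappa e^{-\kappa t}\Big(1-\exp\Big(-\kappa\int_0^t\Theta(x-2\tau\xi_j)\,d\tau\Big)\Big)dt .
\]
Since $1-e^{-Aa}\le A(1-e^{-a})$ for $A\ge1$ and $a\ge0$, the weight $q_j$ is $r$-tempered with the same constants as $\Theta$, whatever $j$ and $\kappa$ are.

If $g$ has frequencies in $Q_j$, then $S_jg=K\phi(rD-j)g$, where $\phi\in C_c^\infty(\R^d)$ equals $|\xi|^2$ on $[-1,1]^d$. By Lemma \ref{lem:mult}(a) there is a constant $C_1$, independent of $j$ and $\kappa$, such that for these $g$
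\begin{equation}\label{eq:S}
\|S_jg\|_{q_j}\le C_1K\|g\|_{q_j},\qquad\|q_jS_jg\|\le C_1K\|q_jg\| .
\end{equation}
From now on $\kappa=(2C_1+2)K$.

\subsection*{Weighted estimates}
In the following proposition, the factor in front of $|u|^2$ on the right hand side need only dominate the product of $\Theta$ with the parametrix. It may be much smaller than $\Theta$.

\begin{prop}\label{prop:key}
Let $w$ be an $r$-tempered weight with $\Theta p_j^\pm\le w$ for all $j$ and both signs. Then
\[
K\sum_j\|u_j\|_{q_j}^2+Z(K)\le C\big(K\|u\|_w^2+\cD\big),
\]
where $C$ depends only on $d$, $\psi$ and the constants of $\Theta$ and $w$.
\end{prop}

\begin{proof}
Let $F_j=Hu_j=\psi_jHu$ and
\[
\cD_j=K\|u_j\|_w^2+\int\frac{|F_j|^2}{K(1+\Theta)}\,dx .
\]
By Lemma \ref{lem:mult}(b) and \eqref{eq:VTheta} we have $\sum_j\cD_j\le C(K\|u\|_w^2+\cD)$. Moreover $Z(K)=K\sum_j\|(H-iK)^{-1}F_j\|^2$. It therefore suffices to prove
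\begin{equation}\label{eq:single}
K\|u_j\|_{q_j}^2+K\|(H-iK)^{-1}F_j\|^2\le C\cD_j .
\end{equation}
We omit the index $j$ on $T,S,X,c,\xi,p^\pm,q$ and $F$, and write $v=u_j$.

Since $Tv=F-Sv$ and $c$ is real, $|X|v|^2|\le2|v|(|F|+|Sv|)$. We multiply the second identity in \eqref{eq:q} by $|v|^2$ and integrate by parts:
\[
\kappa\|v\|_q^2=\kappa\int\Theta p^+|v|^2+\int qp^+X|v|^2\le\kappa\|v\|_w^2+2\int qp^+|v|(|F|+|Sv|).
\]
Here $(qp^+)^2(1+\Theta)\le q+w$, and so
\[
2\int qp^+|v||F|\le K\|v\|_q^2+\cD_j .
\]
By \eqref{eq:S}, the term containing $Sv$ is at most $2C_1K\|v\|_q^2$. In view of the choice of $\kappa$ we conclude that
\begin{equation}\label{eq:mass}
K\|v\|_q^2\le C\cD_j .
\end{equation}

Next we have $T(qv)=q(F-Sv)-i(Xq)v$. Together with the first identity in \eqref{eq:q} this gives
\begin{equation}\label{eq:split}
F=(T-i\kappa)(qv)+qSv+p^-G,\qquad G=F+i\kappa\Theta v .
\end{equation}
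The operator $T$ is selfadjoint, and
\[
(T-i\kappa)^{-1}g(x)=i\int_0^\infty e^{-(\kappa+ic)t}g(x-2t\xi)\,dt .
\]
By \eqref{eq:ode}, $(1+\Theta)p^-=1-\kappa^{-1}Xp^-$. An integration by parts in $t$ therefore shows that
\[
\int_0^\infty e^{-\kappa t}\big((1+\Theta)p^-\big)(x-2t\xi)\,dt\le2/\kappa .
\]
Using the Cauchy--Schwarz inequality in $t$ and then integrating in $x$, we find
\[
\|(T-i\kappa)^{-1}(p^-G)\|^2\le\frac2{\kappa^2}\int\frac{p^-|G|^2}{1+\Theta}
\le\frac4{\kappa^2}\int\frac{|F|^2}{1+\Theta}+4\|v\|_w^2\le\frac CK\cD_j .
\]
The other two terms in \eqref{eq:split} contribute at most $\|qv\|+\kappa^{-1}\|qSv\|\le C\|v\|_q$ to $\|(T-i\kappa)^{-1}F\|$. With \eqref{eq:mass} we obtain $K\|(T-i\kappa)^{-1}F\|^2\le C\cD_j$. The frequencies of $F$ lie in $Q_j$, where the symbols of $H$ and $T$ differ by at most $dK$. Hence $\|(H-iK)^{-1}F\|\le C\|(T-i\kappa)^{-1}F\|$, and \eqref{eq:single} follows.
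\end{proof}

\begin{lem}\label{lem:weighted}
Let $K'\ge2\kappa+4C_1K$. If $g$ has frequencies in $Q_j$, then
\[
\|q_jK'(H+iK')^{-1}g\|\le4\|q_jg\| .
\]
\end{lem}

\begin{proof}
By \eqref{eq:q} we have $X_jq_j\ge-\kappa q_j$, hence $q_j(x)\le e^{\kappa t}q_j(x+2t\xi_j)$ for $t\ge0$. Since
\[
(T_j+iK')^{-1}h(x)=-i\int_0^\infty e^{-(K'-ic_j)t}h(x+2t\xi_j)\,dt,
\]
it follows that $\|q_j(T_j+iK')^{-1}h\|\le(2/K')\|q_jh\|$. The function $v=K'(H+iK')^{-1}g$ has frequencies in $Q_j$ and solves $(T_j+iK')v=K'g-S_jv$. By \eqref{eq:S}, $\|q_jv\|\le2\|q_jg\|+\frac12\|q_jv\|$.
\end{proof}

\subsection*{Thin sets}
We also need to know that functions with frequencies in a shell cannot concentrate on thin sets. This will be deduced from the following result, in which $\sigma$ is the surface measure on the unit sphere in $\R^d$.

\begin{thm}[Carbery, Iliopoulou and Wang \cite{CIW}]\label{thm:CIW}
For every $\eps>0$ there is a constant $C_\eps$ such that
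\[
\int_{B_R}|\widehat{g\,d\sigma}|^2w\,dx\le C_\eps R^\eps\sup_{\mathcal T}\Big(\int_{\mathcal T}w^{\frac{d+1}2}dx\Big)^{\frac2{d+1}}\int|g|^2d\sigma
\]
for all $R\ge1$, all balls $B_R$ of radius $R$, all $g\in L_2(\sigma)$ and all weights $w\ge0$ on $\R^d$. The supremum is taken over all tubes $\mathcal T$ of dimensions $R^{1/2}\times\dots\times R^{1/2}\times R$.
\end{thm}

The theorem is stated in \cite{CIW} for strictly convex patches with nonvanishing curvature. The sphere is a finite union of such patches.

\begin{lem}\label{lem:thin}
Fix $\eps>0$. Let $\lambda$ be large, $1\le K\le\lambda$ and $\delta\ge\lambda^{-1}$. Let $\Sigma$ be a periodic Borel set with $|\Sigma\cap B|\le\delta|B|$ for all balls $B$ of radius $K^{-1/2}$. Then
\[
\|1_\Sigma K(H+iK)^{-1}g\|^2\le C\lambda^\eps\delta^{\frac2{d+1}}\|g\|^2,\qquad g\in L_2(\T^d).
\]
\end{lem}

\begin{proof}
Let $\Pi_m$, $m\in\Z$, be the projection onto the frequencies with $mK\le|\xi|^2-\lambda^2<(m+1)K$. We claim that
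\begin{equation}\label{eq:shell}
\|1_\Sigma v\|^2\le C\lambda^\eps\delta^{\frac2{d+1}}\|v\|^2\quad\text{if }v=\Pi_mv\text{ and }|m|K\le\lambda^2/2 .
\end{equation}
On the range of $\Pi_m$, the operator $K(H+iK)^{-1}$ has norm at most $C/(1+|m|)$. On the sum of the ranges with $|m|K>\lambda^2/2$ its norm is at most $C/\lambda$. So the lemma follows from \eqref{eq:shell} and the Cauchy--Schwarz inequality in $m$.

To prove \eqref{eq:shell} let $\ell=\lambda/K\ge1$. Fix a Schwartz function $\zeta$ with $|\zeta|\ge1$ on the unit ball and $\hat\zeta$ supported in the unit ball. For $y\in\R^d$ let $f=\zeta((\cdot-y)/\ell)v\in L_2(\R^d)$. Then $\hat f$ is supported in $\{|\xi|\in I\}$, where $I\subset[\lambda/2,2\lambda]$ is an interval of length at most $C/\ell$. With $g_\rho(\vartheta)=\hat f(\rho\vartheta)$ we have
\[
f(x)=(2\pi)^{-d}\int_I\rho^{d-1}\,\widehat{g_\rho\,d\sigma}(-\rho x)\,d\rho .
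\]
We apply Theorem \ref{thm:CIW} with $R=\rho\ell\le2\lambda^2$ and the characteristic function of $-\rho\Sigma$ as the weight. After division by $\rho$, a tube $\mathcal T$ has width comparable to $K^{-1/2}$ and length $\ell\ge K^{-1/2}$. Hence the weight has integral at most $C\delta|\mathcal T|\le C\delta R^{(d+1)/2}$ over $\mathcal T$. We obtain
\[
\int_{\Sigma\cap B(y,\ell)}|\widehat{g_\rho\,d\sigma}(-\rho x)|^2dx\le C\lambda^\eps\delta^{\frac2{d+1}}\rho^{1-d}\ell\int|g_\rho|^2d\sigma .
\]
The Cauchy--Schwarz inequality in $\rho$ and Plancherel's theorem now give
\[
\int_{\Sigma\cap B(y,\ell)}|v|^2dx\le C\lambda^\eps\delta^{\frac2{d+1}}\int_{\R^d}|\zeta((x-y)/\ell)|^2|v(x)|^2dx .
\]
Integration over $y\in\T^d$ and division by $\ell^d$ yield \eqref{eq:shell}.
\end{proof}

\section{Energy Decay}\label{sec:decay}

The Schr\"odinger group on $\T^d$ is observable from every nonempty open set, see Jaffard \cite{Ja}, Komornik \cite{Ko}, and Anantharaman and Maci\`a \cite{AM}. By \cite{Mi}, see also \cite{BZ}, this implies
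\[
\|v\|\le C\big(\|Hv\|+\|v\|_{L_2(\omega)}\big),\qquad v\in H^2(\T^d),
\]
with $C$ independent of $\lambda$. We apply this to $v=u-z$, where $z=(H-iK)^{-1}Hu$. Since $Hv=-iKz$, we infer from \eqref{eq:trivial} that
\begin{equation}\label{eq:obs}
\|u\|^2\le C\big(KZ(K)+\cD\big),\qquad K\ge1 .
\end{equation}

\subsection*{Dampings of finite regularity}
Here a single scale suffices.

\begin{proof}[Proof of Theorem {\rm\ref{thm:G}}]
We may assume $2/(s+2)<\alpha<1$. Let $K=\lambda^\alpha$ and $r=K^{-1/2}$. Then $\lambda r^s=\lambda^{-\gamma}K$ with $\gamma=\alpha(s+2)/2-1>0$. Take $\Theta$ from Lemma \ref{lem:theta}. Proposition \ref{prop:key} with $w=\Theta$ gives $Z(K)\le C\cD$. The assertion follows from \eqref{eq:obs} and Lemma \ref{lem:reduction}.
\end{proof}

\subsection*{Smooth dampings}
For $\Theta=V_r/K$, the quantity $K\|u\|_\Theta^2$ is in general much larger than $\cD$, because $u$ may concentrate where $V$ is much smaller than $V_r$. We will see that the product of $\Theta$ with the parametrix is almost bounded. This lets us replace $\Theta$ by $\min(\Theta,1)$, and the truncated quantity can be estimated in terms of a finer scale.

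\begin{proof}[Proof of Theorem {\rm\ref{thm:smooth}}]
Let $0<\beta<1/3$. We fix an integer $n\ge6/\beta$ and set
\[
\eps=\frac{\beta}{6(d+1)n},\qquad L=\lambda^{3\eps},\qquad\eta=\lambda^{-\beta}.
\]
We shall prove that, for large $\lambda$,
\begin{equation}\label{eq:rec}
Z(K)\le C\lambda^{2\beta}\cD+\tfrac12Z(LK)\quad\text{if }\lambda^\beta\le K\le\lambda/L .
\end{equation}
For $K>\lambda/L$ we have $Z(K)\le\|Hu\|^2/K\le CL\cD\le C\lambda^{2\beta}\cD$ by \eqref{eq:trivial}. Iterating \eqref{eq:rec}, we thus obtain $Z(\lambda^\beta)\le C\lambda^{2\beta}\cD$. Then \eqref{eq:obs} and Lemma \ref{lem:reduction} give \eqref{eq:R} with $\alpha=3\beta$, which proves the theorem.

Fix $K$ as in \eqref{eq:rec} and let
\[
r=K^{-1/2},\qquad\Theta=V_r/K,\qquad\theta=\min(\Theta,1),\qquad Y=K\|u\|_\theta^2 .
\]
By Lemma \ref{lem:smooth}(a), $\Theta$ and $\theta$ are $r$-tempered, and \eqref{eq:VTheta} is obvious.

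\emph{Step 1: The gain.}
Inserting Lemma \ref{lem:smooth}(c) into \eqref{eq:p} gives $p_j^\pm\le(1+\lambda^{-\eps}\Theta)^{-1}$. Consequently
\begin{equation}\label{eq:gain}
\Theta p_j^\pm\le\lambda^\eps\theta,\qquad\theta\le2\lambda^\eps q_j .
\end{equation}
So Proposition \ref{prop:key} applies with $w=\lambda^\eps\theta$, and
\begin{equation}\label{eq:step1}
K\sum_j\|u_j\|_{q_j}^2+Z(K)\le C(\lambda^\eps Y+\cD).
\end{equation}

\emph{Step 2: The channels.}
Let $\Sigma=\{V<\eta V_r\}$ and $K'=LK\le\lambda$. For $g=(g_j)_{j\in\Z^d}$ in $\ell_2(L_2(\T^d))$ define
\[
\mathcal Rg=1_\Sigma\,K'(H+iK')^{-1}\sum_j\psi_jg_j .
\]
By Lemma \ref{lem:smooth}(b), the density of $\Sigma$ in any ball of radius $K'^{-1/2}=L^{-1/2}r$ is at most $CL^{d/2}\eta^{1/n}$. For large $\lambda$ this is less than $\delta=\lambda^{-3(d+1)\eps}$. Lemma \ref{lem:thin}, with $K'$ in place of $K$, and Lemma \ref{lem:mult}(c) therefore give
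\begin{equation}\label{eq:N0}
\|\mathcal Rg\|^2\le C\lambda^{-5\eps}\sum_j\|g_j\|^2 .
\end{equation}
On the other hand, the functions $v_j=K'(H+iK')^{-1}\psi_jg_j$ have frequencies in $Q_j$. We apply Lemma \ref{lem:mult}(c) with the weight $\theta^2$ and a multiplier equal to $1$ on $[-1,1]^d$. Then we use \eqref{eq:gain}, Lemma \ref{lem:weighted} and Lemma \ref{lem:mult}(a). The result is
\begin{equation}\label{eq:N1}
\|\theta\,\mathcal Rg\|^2\le C\sum_j\|\theta v_j\|^2\le C\lambda^{2\eps}\sum_j\|q_jv_j\|^2\le C\lambda^{2\eps}\sum_j\|q_jg_j\|^2 .
\end{equation}
Interpolation with change of measure \cite{SW}, halfway between \eqref{eq:N0} and \eqref{eq:N1}, yields
\begin{equation}\label{eq:step2}
\|\mathcal Rg\|_\theta^2\le C\lambda^{-3\eps/2}\sum_j\|g_j\|_{q_j}^2 .
\end{equation}

\emph{Step 3: Conclusion.}
Outside $\Sigma$ we have $K\theta\le V_r\le V/\eta$. On $\Sigma$ we use $\sum_j\psi_ju_j=u$ to write
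\[
u=i\mathcal R\big((u_j)_j\big)+(H+iK')^{-1}Hu .
\]
The last term, taken on all of $\T^d$, has squared norm $Z(K')/K'$. With \eqref{eq:step2} and \eqref{eq:step1} we obtain
\[
Y\le\lambda^\beta\cD+2L^{-1}Z(LK)+C\lambda^{-3\eps/2}(\lambda^\eps Y+\cD).
\]
For large $\lambda$ it follows that $Y\le C\lambda^\beta\cD+4L^{-1}Z(LK)$. A second application of \eqref{eq:step1} now shows that
\[
Z(K)\le C\lambda^{\beta+\eps}\cD+C\lambda^{-2\eps}Z(LK),
\]
and this implies \eqref{eq:rec}.
\end{proof}

\section{The Two-Dimensional Torus}\label{sec:2d}

For $d=2$ the critical frequencies lie on finitely many lines of the lattice $\Z^2$. Near the circle $|\xi|=\lambda$, such a line can be isolated by a multiplier that acts on the spatial scale $\lambda^{-1/2}$. This is the scale on which Glaeser's inequality controls $\lambda b$, and it reduces the problem to an ordinary differential equation without any loss.

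\subsection*{The one-dimensional estimate}
\begin{lem}\label{lem:1d}
Let $\Lambda\ge1$, $C_0\ge1$ and $0<\ell\le1$. Let $W>0$ be a bounded $\Lambda$-periodic Borel function on $\R$ with $\int_0^\Lambda W\ge1/\ell$ and
\begin{equation}\label{eq:remez}
\sup_JW\le C_0\Big(\frac1{|J|}\int_JW+\frac1{|J|^2}\Big)
\end{equation}
for all intervals $J$ with $|J|\le\ell$. Put $W_0=(W-(2\Lambda\ell)^{-1})_+$. Then
\[
\int_0^\Lambda|\phi|^2\le\frac C\ell\int_0^\Lambda\Big(W_0|\phi|^2+\frac{|\phi''+E\phi|^2}W\Big)
\]
for all $E\in\R$ and all smooth $\Lambda$-periodic $\phi$, with $C=C(C_0,\Lambda)$.
\end{lem}

\begin{proof}
Let $G=-\phi''-E\phi$. For an interval $I$ write $\cD_I=\int_I(W_0|\phi|^2+|G|^2/W)$, and let $\cD_*=\cD_{[0,\Lambda]}$. Norms are taken over $[0,\Lambda]$.

Suppose first that $E<0$. Then
\[
\|\phi'\|^2\le|\langle G,\phi\rangle|\le\cD_*^{1/2}\big(\cD_*+\ell^{-1}\|\phi\|^2\big)^{1/2}.
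\]
As $\int_0^\Lambda W_0\ge1/(2\ell)$, we also have $\min|\phi|^2\le2\cD_*$. The assertion follows from $\|\phi\|^2\le C(\min|\phi|^2+\|\phi'\|^2)$.

Now let $E=\mu^2$ with $\mu\ge0$. By continuity, every point is the centre of an interval $I$ with $|I|\le\Lambda$ and
\[
m:=\int_IW=\frac1{\min(|I|,\ell)} .
\]
Each point of $I$ lies in a subinterval of length $1/m$, so \eqref{eq:remez} gives $W\le2C_0m^2$ on $I$. Moreover $m|I|\ge1$ and $\int_I(W-W_0)\le m/2$. We claim that
\begin{equation}\label{eq:local}
\sup_I|\phi|^2\le C|I|^2m\,\cD_I .
\end{equation}
Since $|I|^3m\le C/\ell$, this implies $\int_I|\phi|^2\le C\cD_I/\ell$. A minimal cover of $[0,\Lambda]$ by such intervals has overlap at most two and lies in $[-\Lambda,2\Lambda]$. So the lemma follows from \eqref{eq:local}.

Let $N=(|\phi'|^2+\mu^2|\phi|^2)^{1/2}$ and $a=\sup_IN$. We have $(N^2)'=-2\re G\bar\phi'$, so the oscillation of $N$ on $I$ is at most
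\[
g:=\int_I|G|\le(m\cD_I)^{1/2}.
\]
Divide $I$ into $k=1+\lfloor8\mu|I|\rfloor$ intervals $J$ of equal length, so that $\mu|J|\le1/8$. We show that
\begin{equation}\label{eq:a}
a^2\le Ck^2m\,\cD_I .
\end{equation}
This is clear if $a\le8g$. Otherwise $N\ge7a/8$ on $I$, and the oscillation of $\phi'$ on each $J$ is at most $\mu a|J|+g\le a/4$. Let
\[
\tau=(64C_0km)^{-1},\qquad\Omega=\{x\in I:|\phi(x)|\le\tau a\}.
\]
Note that $\mu\tau\le\mu|I|/k\le1/8$. If $x_0\in\Omega\cap J$, then $|\phi'(x_0)|\ge3a/4$, and therefore $|\phi(x)-\phi(x_0)|\ge a|x-x_0|/2$ on $J$. Hence $|\Omega\cap J|\le8\tau$, and
\[
\int_\Omega W\le2C_0m^2\cdot8k\tau=m/4 .
\]
It follows that $\int_{I\setminus\Omega}W_0\ge m/4$. Thus $\tau^2a^2m/4\le\cD_I$, which is \eqref{eq:a}.

If $\mu|I|\ge1$, then $|\phi|\le a/\mu\le9|I|a/k$ on $I$, and \eqref{eq:local} follows. If $\mu|I|<1$, then $k\le9$, and we use $|\phi|\le\inf_I|\phi|+a|I|$ together with $\inf_I|\phi|^2\le2\cD_I/m\le2|I|^2m\cD_I$.
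\end{proof}

\subsection*{The upper bound}
Let $s$ and $b$ be as in Theorem \ref{thm:2d}, and let $\alpha=1/(s+2)$ and $\ell=\lambda^{-\alpha}$. By Lemma \ref{lem:reduction} we have to show that $\|u\|^2\le C\cD/\ell$.

\emph{Step 1: Resonant frequencies.}
Choose a real trigonometric polynomial $\chi$ with mean value $1$ and $\chi\le C1_\omega$. It is obtained by approximating a nonnegative continuous function supported in $\omega$ uniformly from below. Let its frequencies have length at most $R\ge1$, and set $\delta=(40R)^{-1/2}$. Let $v$ be the part of $u$ with frequencies in
\[
\mathcal A=\{\xi\in\Z^2:||\xi|^2-\lambda^2|\le\delta\lambda^{1/2}\}.
\]
By \eqref{eq:trivial} we have $\|u-v\|^2\le C\cD$, and hence also $\|v\|^2_{L_2(\omega)}\le C\cD$. Call $\xi\in\mathcal A$ \emph{resonant} if $\xi+e\in\mathcal A$ for some $e\in\Z^2$ with $0<|e|\le R$. Write $v=v_0+v_1$, where $v_1$ contains the resonant frequencies. Then
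\[
\int\chi|v|^2=\|v_0\|^2+\int\chi|v_1|^2,
\]
so that $\|u\|^2\le C(\cD+\|v_1\|^2)$.

Let $\xi$ and $\xi+e$ be as above, and rotate the coordinates so that $e$ points along the $x_1$-axis. Functions on $\T^2$ then have the period $\Lambda=2\pi|e|$ in both variables, and their frequencies lie in $(|e|^{-1}\Z)^2$. From $|2\xi\cdot e+|e|^2|\le2\delta\lambda^{1/2}$ we get $|\xi_1|\le\delta\lambda^{1/2}+R$. For large $\lambda$, the number $k=\xi_2$ therefore satisfies
\begin{equation}\label{eq:k}
|\lambda^2-k^2|\le2\delta^2\lambda .
\end{equation}
The number of pairs $(e,k)$ with \eqref{eq:k} is bounded independently of $\lambda$. We fix one of them and denote by $u^k=e^{ikx_2}\phi(x_1)$ the part of $u$ with frequencies on the line $\xi_2=k$. It remains to prove that $\|u^k\|^2\le C\cD/\ell$.

\emph{Step 2: Isolating the line.}
Let $r=\lambda^{-1/2}$. Choose $\psi_0\in C_c^\infty(\R^2)$ with $0\le\psi_0\le1$, $\psi_0=1$ for $|\xi|\le2\delta$ and $\psi_0=0$ for $|\xi|\ge4\delta$. Put $\Psi=\psi_0(r(D-(0,k)))$. A frequency $\xi$ of $u^k-\Psi u$ is of one of two kinds.
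\begin{itemize}
\item[(i)] $\xi_2=k$ and $\xi_1^2\ge4\delta^2\lambda$.
\item[(ii)] $\xi_2\ne k$ and $|\xi-(0,k)|\le4\delta\lambda^{1/2}$. In this case $\xi_1^2\le16\delta^2\lambda$ and $|\xi_2^2-k^2|\ge\lambda/R=40\delta^2\lambda$.
\end{itemize}
In both cases \eqref{eq:k} implies $||\xi|^2-\lambda^2|\ge2\delta^2\lambda$. By \eqref{eq:trivial},
\[
\|u^k-\Psi u\|_V^2\le C\lambda\cdot\lambda^{-2}\|Hu\|^2\le C\cD .
\]
By Lemma \ref{lem:glaeser}, $b$ satisfies $(G_{s'})$ with $s'=\min(s,2)$. The assumption $s>\sqrt2$ means precisely that $\alpha>1-s'/2$. Hence Lemma \ref{lem:theta} applies for large $\lambda$ with $K=(4\Lambda\ell)^{-1}$ and a suitable $\gamma>0$. It furnishes an $r$-tempered weight $\Theta$ with $(V-2K)_+\le2K\Theta\le CV$. Lemma \ref{lem:mult}(a) now gives
\begin{equation}\label{eq:row}
\int(V-2K)_+|u^k|^2\le2\|u^k-\Psi u\|_V^2+4K\|\Psi u\|_\Theta^2\le C\cD .
\end{equation}

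\emph{Step 3: Averaging.}
Denote the mean value in $x_2$ by $\langle\cdot\rangle$, and let $W=\langle V\rangle=\lambda\langle b\rangle+\nu$. The function $\langle b\rangle$ inherits from $b$ the regularity $C^s$ or the condition $(G_s)$. In either case
\[
\sup_J\langle b\rangle\le C\Big(\frac1{|J|}\int_J\langle b\rangle+|J|^s\Big)
\]
for all intervals $J$. Under $(G_s)$ this is immediate. In $C^s$ it follows from Taylor's formula, the equivalence of norms on polynomials of bounded degree, and $b\ge0$. Since $\lambda|J|^s\le|J|^{-2}$ for $|J|\le\ell$, Condition \eqref{eq:remez} holds. Moreover $\int_0^\Lambda W\ge\lambda/C\ge1/\ell$ for large $\lambda$.

With $E=\lambda^2-k^2$ we have $-\phi''-E\phi=\langle e^{-ikx_2}Hu\rangle$. By the Cauchy--Schwarz inequality and by convexity,
\[
|\phi''+E\phi|^2\le W\big\langle|Hu|^2/V\big\rangle,\qquad W_0=(W-2K)_+\le\langle(V-2K)_+\rangle .
\]
So Lemma \ref{lem:1d} and \eqref{eq:row} yield $\|u^k\|^2\le C\cD/\ell$. This proves \eqref{eq:R} with $\alpha=1/(s+2)$.

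\subsection*{Optimality}
For completeness we include a short proof of the lower bound, which is due to Kleinhenz \cite{K1}. The damping $b(x)=(-\sin x_1)_+^s$ belongs to $C^s$ and satisfies $(G_s)$. Let $\lambda^2=k^2+1$ with $k\in\mathbb N$ large, and let $\ell=\lambda^{-1/(s+2)}$. Choose a periodic cut-off function $\chi$ which equals $1$ on $[-\ell,\pi+\ell]$, vanishes modulo $2\pi$ outside $[-2\ell,\pi+2\ell]$, and satisfies $|\chi^{(j)}|\le C\ell^{-j}$ for $j\le2$. Put
\[
u=e^{ikx_2}\chi(x_1)\sin x_1 .
\]
Then $|Hu|\le C/\ell$, and $Hu$ is supported where $\lambda b$ is comparable to $\ell^{-2}$. Also $(\lambda b)^{1/2}|u|\le C$. Hence $P_\lambda u=(\lambda b)^{1/2}g$, where $g$ is uniformly bounded and supported in a set of measure at most $C\ell$.

Let $y=(P_\lambda^*)^{-1}u$. Then $\lambda\int b|y|^2\le\|u\|\|y\|\le\|P_\lambda^{-1}\|\|u\|^2$, and therefore
\[
\|u\|^2=\langle P_\lambda u,y\rangle\le\|g\|\,\|(\lambda b)^{1/2}y\|\le C\ell^{1/2}\|P_\lambda^{-1}\|^{1/2}\|u\| .
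\]
Since $\|u\|$ is bounded from below, $\|P_\lambda^{-1}\|\ge\lambda^{1/(s+2)}/C$. The proof of Theorem \ref{thm:2d} is complete.

\begin{thebibliography}{99}

\bibitem{AL} N.~Anantharaman and M.~L\'eautaud, \emph{Sharp polynomial decay rates for the damped wave equation on the torus}, with an appendix by S.~Nonnenmacher, Anal. PDE 7 (2014), 159--214.

\bibitem{AM} N.~Anantharaman and F.~Maci\`a, \emph{Semiclassical measures for the Schr\"odinger equation on the torus}, J. Eur. Math. Soc. 16 (2014), 1253--1288.

\bibitem{BLR} C.~Bardos, G.~Lebeau and J.~Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992), 1024--1065.

\bibitem{BT} A.~Borichev and Y.~Tomilov, \emph{Optimal polynomial decay of functions and operator semigroups}, Math. Ann. 347 (2010), 455--478.

\bibitem{BD} J.~Bourgain and C.~Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

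\bibitem{BG} Yu.~A.~Brudnyi and M.~I.~Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 344--355.

\bibitem{BH} N.~Burq and M.~Hitrik, \emph{Energy decay for damped wave equations on partially rectangular domains}, Math. Res. Lett. 14 (2007), 35--47.

\bibitem{BZ} N.~Burq and M.~Zworski, \emph{Geometric control in the presence of a black box}, J. Amer. Math. Soc. 17 (2004), 443--471.

\bibitem{CIW} A.~Carbery, M.~Iliopoulou and H.~Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. 40 (2024), 1387--1418.

\bibitem{DK} K.~Datchev and P.~Kleinhenz, \emph{Sharp polynomial decay rates for the damped wave equation with H\"older-like damping}, Proc. Amer. Math. Soc. 148 (2020), 3417--3425.

\bibitem{DKP} K.~Datchev, P.~Kleinhenz and A.~Prouff, \emph{Geometry of wave damping on the torus}, preprint, 2025.

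\bibitem{Fe} C.~Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. 9 (1983), 129--206.

\bibitem{Gl} G.~Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier 13 (1963), 203--210.

\bibitem{GIOW} L.~Guth, A.~Iosevich, Y.~Ou and H.~Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem{Ja} S.~Jaffard, \emph{Contr\^ole interne exact des vibrations d'une plaque rectangulaire}, Portugal. Math. 47 (1990), 423--429.

\bibitem{K1} P.~Kleinhenz, \emph{Stabilization rates for the damped wave equation with H\"older-regular damping}, Comm. Math. Phys. 369 (2019), 1187--1205.

\bibitem{K2} P.~Kleinhenz, \emph{Decay rates for the damped wave equation with finite regularity damping}, Math. Res. Lett. 29 (2022).

\bibitem{Ko} V.~Komornik, \emph{On the exact internal controllability of a Petrowsky system}, J. Math. Pures Appl. 71 (1992), 331--342.

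\bibitem{KS} T.~Krietenstein and E.~Schrohe, \emph{Bounded $H^\infty$-calculus for a degenerate elliptic boundary value problem}, arXiv preprint, 2017; Math. Ann. 383 (2022).

\bibitem{Mi} L.~Miller, \emph{Controllability cost of conservative systems: resolvent condition and transmutation}, J. Funct. Anal. 218 (2005), 425--444.

\bibitem{RdF} J.~L.~Rubio de Francia, \emph{Estimates for some square functions of Littlewood--Paley type}, Publ. Sec. Mat. Univ. Aut\`onoma Barcelona 27 (1983), 81--108.

\bibitem{St} R.~Stahn, \emph{Optimal decay rate for the wave equation on a square with constant damping on a strip}, Z. Angew. Math. Phys. 68 (2017), Paper No.~36.

\bibitem{SW} E.~M.~Stein and G.~Weiss, \emph{Interpolation of operators with change of measures}, Trans. Amer. Math. Soc. 87 (1958), 159--172.

\bibitem{Su} C.~Sun, \emph{Sharp decay rate for the damped wave equation with convex-shaped damping}, Int. Math. Res. Not. 2023, 5905--5973.

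\end{thebibliography}

\end{document}
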